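\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{property}[theorem]{Property}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\tO}{\widetilde O}
\newcommand{\Link}{\mathrm{Link}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\title{Dynamic Maximal Matching in Polylogarithmic Time\\ Against an Adaptive Adversary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that maintains a maximal matching in an $n$-vertex graph under edge insertions and deletions, with $\log^{O(1)}n$ amortized update time against an \emph{adaptive} adversary. The matching is always maximal, and the adversary may see every random bit used so far. In particular, a $2$-approximate minimum vertex cover can be maintained in this time, with no additional $\epsilon$ in the ratio.

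Polylogarithmic update time has been known against an \emph{oblivious} adversary since Baswana, Gupta and Sen~[FOCS'11]. Against an adaptive adversary, the first sublinear bound is due to Bernstein et al.~[STOC'25], and the best previous bound is $n^{1/2+o(1)}$, due to Chuzhoy, Khanna and Song~[STOC'26].

We maintain a hierarchy of nearly regular expanders that does not depend on the matching. Each expander keeps its own vertices matched by switching short alternating paths that were reserved in advance. High-degree vertices that fit into no expander are organized into virtual expanders, whose edges are such paths.
\end{abstract}

\tableofcontents

\section{Introduction}

A matching $M$ in a graph $G=(V,E)$ is \emph{maximal} if every edge has a matched endpoint. In the dynamic problem, $G$ starts with $n$ vertices and no edges, and the algorithm must support two operations.

\smallskip\noindent{\sc Insert}$(u,v)$: add the edge $uv$, and report the changes to $M$.

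\smallskip\noindent{\sc Delete}$(u,v)$: remove the edge $uv$, and report the changes to $M$.

\smallskip\noindent
The matching must be maximal after each operation. The \emph{amortized update time} is $t$ if, for every $T$, the first $T$ updates take expected time at most $tT$. An \emph{oblivious} adversary fixes the updates in advance. An \emph{adaptive} adversary chooses each update after seeing the previous outputs, and we also let it see all past random bits.

\head{Perspective:}
The endpoints of a maximal matching form a $2$-approximate vertex cover, that is, an $f$-approximate unweighted set cover for frequency $f=2$. Against an oblivious adversary the problem is well understood~\cite{BGS,Sol}. Those algorithms match a vertex to a random neighbor, and argue that many other edges get deleted before the chosen one. Abboud et al.~\cite{AAGPS} carried this argument over to set cover. Bhattacharya, Henzinger and Nanongkai~\cite{BHN} then removed the oblivious adversary assumption for set cover at ratio $(1+\epsilon)f$. They did so by maintaining a fractional packing, and pointed out that no way was known to derandomize the argument for maximal matching itself.

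For maximal matching, nothing better than $O(n)$ was known in dense graphs against an adaptive adversary until the work of Bernstein, Bhattacharya, Kiss and Saranurak~\cite{BBKS}. Chuzhoy, Khanna and Song~\cite{CKS} improved their bound to $n^{1/2+o(1)}$. A polynomial gap between the two adversaries could have been inherent: for maximal independent set it is, under a standard hypothesis~\cite{BBFKS}. We show that for maximal matching it is not.

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
\textbf{Reference} & \textbf{Update Time} & \textbf{Adaptive adversary?} & \textbf{Deterministic?}\\ \hline
\cite{BGS} & $O(\log n)$ & no & no\\
\cite{Sol} & $O(1)$ & no & no\\
\cite{NS} & $O(\sqrt{|E|})$ & yes & yes\\
\cite{BBKS} & $\tO(n^{8/9})$ & yes & yes\\
\cite{BBKS} & $\tO(n^{3/4})$ & yes & no\\
\cite{CKS} & $n^{1/2+o(1)}$ & yes & yes\\
\textbf{This paper} & $\log^{O(1)}n$ & \textbf{yes} & no\\ \hline
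\end{tabular}
\caption{Results on fully dynamic maximal matching. $\tO$ hides factors $\log^{O(1)}n$.}
\end{table}

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, after $\tO(n)$ preprocessing, maintains a maximal matching with $\log^{O(1)}n$ amortized update time against an adaptive adversary. The output is always correct. For polynomially many updates, the time bound also holds with high probability.
\end{theorem}

\begin{corollary}
A $2$-approximate minimum vertex cover and a $2$-approximate maximum matching can be maintained with the same guarantees.
\end{corollary}

The exponent of the logarithm is a very large constant, which we do not optimize. We do not obtain a deterministic or a worst-case bound.

\subsection{Technical Overview}

\noindent{\bf Previous Approaches:}
The algorithms of~\cite{BBKS,CKS} keep most vertices of large degree matched inside a sparse subgraph. They verify maximality by scanning the vertices that are left over. We instead keep \emph{every} vertex matched outside a set $V_0$ that induces a graph of polylogarithmic degree. Inside $V_0$, maximality can be restored by scanning neighbors. As in~\cite{OR,BGS,BHN}, $V_0$ is the bottom of a hierarchy with up to logarithmically many levels. The difficulty is that we cannot afford to lose even a constant factor per level when an unmatched vertex is passed down.

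\head{Our Approach and the Showcase (One Expander):}
Let $G$ be a $d$-regular bipartite expander, which we call a \emph{core}. Set aside small disjoint layers $Z_1,Z_2,\dots$ of halving sizes. An unmatched vertex takes a random alternating walk, as in~\cite{GKK}, until it can take a vertex of $Z_1$. This leaves one unmatched vertex in $Z_1$, which moves to $Z_2$ in the same way, and so on. One unmatched vertex never becomes two. When a layer has taken too many vertices from the next one, we recompute its matching. Both sides of the core have the same size, so almost all the taken vertices are returned. The layers resemble the vortex of iterative absorption~\cite{GKLO}.

Deep layers span few edges. We therefore join their vertices by \emph{links}: short paths whose interior vertices are matched among themselves, so that the whole path behaves like one edge. With links we can continue until the last layer has density $d^{-\Theta(1)}$. It is then so sparse that each of its vertices can have a private alternating path to $V_0$.

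\head{The Fully-Dynamic Algorithm (Sketched).}
In a general graph, a vertex with many neighbors at lower levels either joins a core or becomes a \emph{thief}, which matches itself to one of those neighbors. Thieves are the main obstacle. By deleting their matched edges, the adversary can move them around and unbalance the cores they steal from.

We let a core offer a number of \emph{slots} on each side, meaning that exactly this many vertices of that side are stolen. Thieves and slots are organized into \emph{virtual cores}, which are treated just like real ones. If too few thieves reach a core for this to work, then their paths continue through it to a lower level, where they are denser. Thieves that reach the bottom get private paths.

All these decisions are independent of the matching, so repairing the matching never changes the structure. Random choices are protected from the adversary by redrawing them in a binary counter, a form of proactive resampling~\cite{BBGNSSS}. This costs a factor $\log n$. In the one place where that factor would compound over the levels, we use a compression argument in the spirit of~\cite{MT,HMRST}.

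\section{Cores}\label{sec:cores}

\head{Parameters:}
Fix a small absolute constant $\xi>0$, and parameters
\begin{equation}\label{eq:par}
\log n\ \ll\ 1/\phi\ \ll\ \ell\ \ll\ 1/\epsilon\ \ll\ q\ \ll\ 1/\gamma\ \ll\ 1/\beta\ \ll\ r\ \ll\ K .
\end{equation}
Each of them is a sufficiently large constant power of the previous one, and $\ell$ is even. Put $\eta=\epsilon^2$ and $\psi=\xi\phi^2/192$. The symbol $p_0$ stands for any quantity $q^{O(1)}$, and $p$ for any quantity $\beta^{-O(1)}$. These exponents do not depend on the later choices in~\eqref{eq:par}. Hence $p_0\gamma$, $p/\sqrt r$ and $pr/K$ are smaller than any fixed power of $1/q$. We assume that $n$ is large and omit immaterial roundings.

Put $\Delta_k=K^{k+20}$, and let $L$ be the least $k\ge0$ with $\Delta_k\ge n$. For a matrix $P$, we write $P(A,B)$ for the sum of the entries in rows $A$ and columns $B$.

\head{Probability:}
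Until the proof of Theorem~\ref{thm:main} we consider $T\le 2n^3$ updates. ``With high probability'' (whp) means with probability $1-n^{-c}$, for a constant $c$ as large as we wish. Every probabilistic statement concerns freshly drawn bits and is conditional on the whole past. Thus it holds against an adaptive adversary. The lemmas of Sections~\ref{sec:analysis} and~\ref{sec:repair} hold whp at all times, and are proved by one joint induction over time.

\head{Batches:}
Several collections of items are kept \emph{in batches}, following~\cite{BS}. A newly inserted item forms a batch of index $0$. While two batches have the same index, they are merged into a batch of the next index. The resulting batch is then \emph{processed} from scratch, with fresh randomness. An item may leave its batch at any time, and may be inserted again. There are $O(\log n)$ batches, and an item is processed $O(\log n)$ times for each insertion of that item.

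\medskip
A \emph{core} of size $N$ and degree $d$ is a bipartite multigraph with $N$ vertices on each side, all degrees in $(1\pm\eta)d$, and a biadjacency matrix whose second singular value is at most $(1-\phi)d$. We always have $N\le n$ and $d\ge\epsilon^{-6}$. The following three lemmas are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:extract}
Let $H$ be a bipartite multigraph with at most $h$ vertices, maximum degree at most $\Delta$, and at least $h\Delta/\Lambda$ edges. Put $d=\phi\Delta/\Lambda^2$, and suppose that no two vertices are joined by more than $\epsilon^6d$ edges. In time $\tO(h\Delta)$ we can find, whp, vertex-disjoint cores of degree $d$ in $H$ whose sizes sum to at least $h/(8\Lambda)$.
\end{lemma}

\begin{lemma}\label{lem:prune}
Let a core undergo at most $\beta Nd$ edge deletions. In total time $\tO(Nd)$ we can maintain a growing set of \emph{pruned} vertices, of size at most $12\tau/\phi$ after $\tau d$ deletions. We also maintain, for each unpruned $u$, a distribution $P_u$ on its undeleted edges to unpruned vertices. Let $P_{uv}$ be the probability that $P_u$ leads to $v$. Then:
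\begin{enumerate}
\item[(a)] every edge has probability at most $2/(\eta d)$;
\item[(b)] $\sum_uP_{uv}\le1+3\epsilon$ for every $v$;
\item[(c)] $P(A,B)\le(1-2\psi)\max(|A|,|B|)$ if $A,B$ lie on opposite sides and $|A|,|B|\le(1-\xi)N$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:mix}
Let $\ell\le t\le3\ell$ and $s\le n$. Let $P_1,\dots,P_t$ be nonnegative matrices with row sums at most $1$ and column sums at most $1+10\epsilon$. Suppose that $P_i(A,B)\le(1-\psi)\max(|A|,|B|)$ whenever $|A|,|B|\le s$. Then every entry of $P_1\cdots P_t$ is at most $(1+\xi)/s$.
\end{lemma}

\section{Our Dynamic Algorithm}\label{sec:alg}

\subsection{Classification of vertices}

We maintain sets $V=V_L\supseteq\dots\supseteq V_0$ and the graphs $G_k=G[V_k]$. The graph $G_k$ will have maximum degree at most $\Delta_k$. \emph{Level} $k\ge1$ receives $G_k$ and selects $V_{k-1}$. In this subsection $k$ is fixed, neighbors are taken in $G_k$, and
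\[\delta=\Delta_{k-1}/5,\qquad\theta=\delta/r .\]

Each vertex of $V_k$ has one of four roles: it is \emph{plain}, \emph{heavy}, a \emph{guard}, or a \emph{member} of a \emph{real core} of level $k$, which is a subgraph of $G_k$. Some members are \emph{exits} of their core, and each exit is \emph{upper} or \emph{lower}. The set $V_{k-1}$ consists of the plain vertices and the lower exits. Initially all vertices are plain.

Heavy vertices, guards and upper exits are the \emph{thieves} of level $k$. A thief has a \emph{list} of neighbors. An entry is \emph{lost} when its edge is deleted or when that neighbor changes its role or stops being an exit. We write $|\mathrm{list}|$ for the original size of a list.

\head{Rule 1 (heavy vertices and new cores).}
Heavy vertices are kept in batches. We insert every vertex that has no role, every plain vertex with more than $4\delta$ plain neighbors (it \emph{rises}), and every heavy vertex that has lost half of its list. To process a batch $A$, repeat the following until $A$ is empty.
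\begin{enumerate}
\item While some vertex of $A$ has at most $\delta$ plain neighbors, make it plain and remove it from $A$.
\item Each vertex of $A$ picks $\delta$ plain neighbors. A plain vertex is \emph{congested} if it is picked at least $\theta$ times.
\item Suppose that at least half of the vertices of $A$ have at least $\delta/2$ uncongested picks. Then these vertices become heavy, with those picks as their lists, and leave $A$.
\item Otherwise apply Lemma~\ref{lem:extract} to the picks of congested vertices. The resulting cores become real cores of level $k$. Their vertices become members, and leave $A$ or stop being plain.
\end{enumerate}
In step 4 there are at most $(r+1)|A|$ vertices and at least $\delta|A|/4$ edges. So we may take $\Lambda=20K(r+1)$, and real cores have degree $d\ge\Delta_k/K^3$. Every round removes a $1/\tO(1)$ fraction of $A$, and step 3 is executed $O(\log n)$ times.

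\head{Rule 2 (exits).}
Real cores are kept in batches. To process a batch, withdraw all exits of its cores, and then \emph{draw} each member as an exit independently with probability $1/K^2$. An exit with more than $\delta$ plain neighbors is upper, and takes $\delta$ of them as its list. The other exits are lower.

An upper exit is withdrawn when it has lost half of its list. A lower exit is withdrawn when it has more than $2\delta$ plain neighbors. A withdrawn exit is an ordinary member again. A core is inserted at its birth. It is inserted again when, since its last draw, $0.1Nd/K^2$ core edges at its exits have been deleted or have lost their exit.

\head{Rule 3 (guards).}
Let $U(w)$ be the set of exits $z$ such that the edge $wz$ joined $G_k$ after $z$ was drawn. We \emph{review} $w$ when it enters $V_k$, after every $\theta$ edge insertions at $w$, and, if $w$ is a guard, when it has lost half of its list. If $|U(w)|\ge2\theta$ at a review, then $w$ gives up any other role and becomes a guard with list $U(w)$. Otherwise $w$ is not a guard. An exit is withdrawn when the sum of $1/|\mathrm{list}|$, over the guards that have it on their lists, exceeds $1/r$.

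\medskip
We order the roles by \emph{rank}. Guards of level $k$ come first, then its heavy vertices and its members that are not exits, then its upper exits, and then everything in $V_{k-1}$. Every entry of a list has lower rank than its owner.

\subsection{Paths, slots and walks}

A \emph{path} is a simple path in $G$ with an odd number of edges. Its first vertex is its \emph{owner} and its last vertex is its \emph{target}. It is \emph{on} if its odd-numbered edges are in the matching, and \emph{off} if its even-numbered edges are. Its interior is matched in both states. Turning it on also matches the owner and the target.

A \emph{slot} is an abstract vertex that belongs to one side of one real core. A \emph{virtual core} is a core with thieves on one side and slots on the other. Its edge $(a,y)$ is a path with owner $a$ whose target lies in the side to which $y$ belongs.

Vertices of $G$ and slots are called \emph{resources}. The resources of a path are its vertices other than the owner, together with the slots it uses (see below). An edge of a core \emph{contains} its two endpoints and, if it is virtual, the resources of its path.

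\head{Rule 4 (balance).}
Every core, real or virtual, runs Lemma~\ref{lem:prune}. At its birth it puts each vertex into its \emph{reserve} $Z$ independently with probability $\gamma$. If a vertex leaves the core for an outside reason, then all its edges are deleted from the core, and so it is pruned. A vertex of the core is \emph{present} if it is not pruned, not evicted, and not an exit.

A virtual core must have equally many present vertices on its two sides. In a real core, the number of present vertices of a side, minus the number of present slots belonging to that side, must be the same for both sides. We restore this by \emph{evicting} present vertices of $Z$. An evicted vertex stays in the data structure of Lemma~\ref{lem:prune}, but its edges are never used or monitored again.

The \emph{wear} of a core is the number of its deleted edges divided by $d$, plus the number of changes to its exits and to the present slots belonging to it. When the wear reaches $\beta N$, the core is dissolved. Pruned and evicted vertices, and the vertices of a dissolved core, are \emph{freed}. A freed member has no role, a freed slot disappears, and a freed thief is handled by Rule 5.

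\medskip
At most $O(\beta N/\phi)$ vertices are pruned or evicted, so whp the reserve never runs out. Moreover,
\begin{equation}\label{eq:freed}
\text{the number of freed vertices is at most $p$ times the total wear.}
\end{equation}

A \emph{walk} from a present vertex takes $2\ell+1$ steps in its core, each drawn from the distribution $P_v$ of the current vertex $v$. It is retried if it meets a vertex that is not present, or repeats a resource.

A path can be \emph{extended} in two ways. Both add an even number of edges. Both are retried, keeping the original path, if they repeat a resource or meet a core vertex that is not present (other than the final exit).
\begin{itemize}
\item \emph{Through a real core.} The target is a present member. Append a walk from it. If the end of the walk has at least $d/(4K^2)$ undeleted core edges to exits, then append one of them at random. Otherwise retry.
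\item \emph{Through a virtual core.} The target is a thief $a$ that is present in a virtual core. Draw an edge $(a,y)$ from $P_a$ and append its path, which ends at a member $b$. Then append an edge drawn from $P_b$. The extended path \emph{uses} the slot $y$, and all slots used by the appended path.
\end{itemize}

\subsection{Routes and virtual cores}

Let $\lambda(v)$ be the level of the core, real or virtual, in which $v$ is present, and let $\lambda(v)=0$ if there is none. There is at most one such core.

A thief of level $k$ goes through the \emph{stages} $k-1,k-2,\dots$. At each stage it either joins a virtual core and stops, or is \emph{passed} to the next stage. A thief that reaches stage $0$ is \emph{sparse}. At stage $j$ a thief has a \emph{$j$-list} of $\Delta_j$ independent random paths, called \emph{$j$-routes}. Each is drawn as follows.
\begin{enumerate}
\item Choose a \emph{parent} uniformly at random. For a thief of level $j+1$, this is the edge to an entry of its list that is not lost. Otherwise it is one of its live retained $(j+1)$-routes (see Rule 5).
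\item If the target is present in a real core of level $j+1$, then extend through that core.
\item If the target is now present in a virtual core of level $j$, then extend through that core.
\end{enumerate}
The target of a $j$-route is thus present in a real core of level $j$, or has $\lambda<\max(j,1)$.

A \emph{real event of level $k$} at a vertex is a change of its role at level $k$, a change of its presence in a real core of level $k$, or the creation of its list. A \emph{stage event of level $j$} is the creation or destruction of a $j$-list (an event at its owner), a change of presence in a virtual core of level $j$, or a flush at level $j$ (Rule 6).

A $j$-route \emph{dies} when one of its edges is deleted from $G$, or when one of its resources undergoes an event of level at least $j$. If it is an edge of a virtual core, then that edge is deleted. Everything that a $j$-route relies on can change only by such an event, so a live route is always valid.

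Ranks never increase along a route, and $O(\ell)$ of its vertices have any given rank. So a route has $O(\ell\log n)$ resources. We write $\ell^*=O(\ell^2\log n)$ for a bound on the number of resources in any object built from $O(\ell)$ routes.

\head{Rule 5 (stages).}
The thieves at stage $j$ are kept in batches. A thief is inserted when it gets a new list at level $j+1$, and when it is passed from stage $j+1$. It is inserted again when it is freed from its virtual core, or when it is in no virtual core of level $j$ and $\epsilon\Delta_j$ of its $j$-routes are dead. An insertion destroys its lists at stages $j$ and below.

To process a batch $A$, dissolve its virtual cores (their thieves stay in $A$), destroy the lists of its thieves at stages $j$ and below, and draw new $j$-lists. If $j\ge1$, then repeat the following until $A$ is empty.
\begin{enumerate}
\item A side of a real core of level $j$ and size $N$ is \emph{congested} if it contains the targets of at least $N\Delta_j/K^3$ routes of $A$.
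\item Suppose that at least half of the thieves in $A$ have fewer than $\epsilon\Delta_j$ routes into congested sides. Then these thieves \emph{retain} their other routes, are passed, and leave $A$.
\item Otherwise give each congested side, with $x$ incoming routes, $\lceil x/\Delta_j\rceil$ tentative slots. Deal its routes to these slots cyclically, thief by thief. Apply Lemma~\ref{lem:extract} to the resulting multigraph. Its cores become virtual cores of level $j$, and their thieves leave $A$. The other tentative slots are discarded.
\end{enumerate}
In step 3 there are at most $3|A|$ vertices and at least $\epsilon\Delta_j|A|/2$ edges, and degrees are at most $\Delta_j$. A congested side has at least $N/K^3\ge\Delta_j/(2K^6)$ slots, so edge multiplicities are $O(K^6)$. Hence the lemma applies with $\Lambda=6/\epsilon$, and virtual cores have degree $d\ge\Delta_j/p$. Again there are $\tO(1)$ rounds, and step 2 is executed $O(\log n)$ times.

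\head{Rule 6 (flushes).}
For a resource $x$, consider the routes, dead or alive, that are in the current $j$-lists and were drawn after the last flush of $x$ at a level $\ge j$. Let $C_j(x)$ count those with target $x$, and let $C'_j(x)$ count those that have $x$ as a resource. Let $I_j(x)$ and $I'_j(x)$ count those whose parent is a $(j+1)$-route with the respective property. Put
\[\nu_j=(1+5\epsilon)^{L-j}(L-j)\,\omega,\qquad \nu'_j=(1+5\epsilon)^{L-j}(L-j)\,\omega',\]
where $\omega\le\omega'$ are quantities of the form $p/r$, fixed in Lemma~\ref{lem:routes}. We \emph{flush} $x$ at level $j$ if
\[I_j(x)>(1+5\epsilon)\nu_{j+1}\Delta_j\qquad\text{or}\qquad I'_j(x)>(1+5\epsilon)\nu'_{j+1}\Delta_j .\]
A flush is an event at $x$. So it kills the routes through $x$ at stages $j$ and below.

\subsection{The dynamic algorithm}

To handle an update, we go through $k=L,\dots,0$. Level $k$ is told first which vertices left $V_k$, then about the edge update, and then which vertices entered $V_k$. We apply the rules of level $k$ and of stage $k$ until none applies. The level is then \emph{stable}.

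Rules 3, 4 and 6 and the withdrawals of Rule 2 have priority. They are exhausted before any random draw for a batch begins, and they wait until the processing of that batch has ended. A vertex that leaves $V_k$, or stops being a thief, loses its lower roles and lists at once. The consequences at a lower level are handled when that level's turn comes.

When all levels are stable we call the subroutine {\sc Repair}, which is described in Section~\ref{sec:repair}. It changes nothing in the structure above. Let $E_k$ be the total number of events of level $k$.

\begin{property}\label{prop:repair}
{\sc Repair} maintains a matching $M'$ that covers every vertex outside $V_0$. Whp its total time is $\tO(T+\sum_kE_k\Delta_k)$.
\end{property}

The output $M$ is $M'$ together with a maximal matching on the vertices of $G_0$ that $M'$ leaves uncovered. We maintain the latter by scanning neighbors, in time $\tO(\Delta_0)=\tO(1)$ per change.

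\section{Analysis of our dynamic algorithm}\label{sec:analysis}

\subsection{The invariants}

\begin{lemma}\label{lem:levels}
Suppose that the levels from $k$ upwards are stable.
\begin{enumerate}
\item[(a)] $G_{k-1}$ has maximum degree at most $\Delta_{k-1}$.
\item[(b)] For each vertex $x$, the sum of $1/|\mathrm{list}|$ over the thieves of level $k$ that have $x$ on their lists is at most $p/r$.
\item[(c)] In a real core of level $k$, each vertex has at most $1.1d/K^2$ edges to exits. On each side, at least $N/2$ vertices have at least $d/(4K^2)$ undeleted edges to exits.
\end{enumerate}
The bound (b) and the first half of (c) also hold while level $k$ is being stabilized, whenever the priority rules are exhausted.
\end{lemma}

\begin{proof}
When a batch of cores draws its exits, each $w\in V_k$ gets at most $2\Delta_k/K^2$ exit neighbors from it, by Chernoff's bound. There are $O(\log n)$ batches. So $w$ has at most $\theta$ exit neighbors outside $U(w)$. If $w$ is not a guard, then $|U(w)|<3\theta$, and $w$ has at most $4\theta$ exit neighbors in all. Vertices of $V_{k-1}$ also have at most $4\delta$ plain neighbors. This gives (a).

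For (b), each execution of step 3 of Rule 1 contributes at most $2/r$, and the current batches contain $O(\log^2n)$ such executions. The list of an upper exit consists of edges that existed at its draw, so upper exits contribute at most $\theta/\delta=1/r$. Guards contribute at most $1/r$ by Rule 3.

The first half of (c) is Chernoff's bound. At a draw, whp at least $0.97Nd/K^2$ undeleted edges join a given side to exits. Later, at most $0.1Nd/K^2$ of them are deleted or lose their exit. An $O(\beta/\phi)$ fraction lose their other endpoint. So at least $0.8Nd/K^2$ remain, and $(0.8-0.25)/1.1=1/2$.
\end{proof}

Every core has the following property:
\begin{equation}\label{eq:thin}
\text{for each vertex $u$, any other resource is contained in at most $pd/r$ edges at $u$.}
\end{equation}
For real cores this is trivial, and for virtual cores it is part of Lemma~\ref{lem:routes}. It implies that $N\ge r/p$. By Chernoff's bound, it also implies that each vertex has at most $1.1\gamma d$ edges into $Z$.

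We often start many random walks at once. The expected number that start at each vertex is their \emph{start measure}.

\begin{lemma}\label{lem:walk}
An attempt at a walk succeeds with probability at least $1-\xi$. A walk is at any given vertex after $t\ge\ell$ steps with probability at most $(1+5\xi)/N$. If the start measure is at most $w$ everywhere, then in expectation each vertex is visited at most $p_0w$ times, and each edge is used at most $p_0w/d$ times.

An attempt at an extension succeeds with probability at least $1/3$. If extensions through a real core have total start measure $W$, then each exit is reached $O(K^2W/N)$ times in expectation.
\end{lemma}

\begin{proof}
The unpruned vertices that are not present are exits or lie in $Z$. So, by Lemma~\ref{lem:prune}(a), a step meets one with probability at most $p_0\gamma$. By~\eqref{eq:thin}, a step repeats a resource with probability at most $p/r$. The claims on walks now follow from Lemma~\ref{lem:mix} and Lemma~\ref{lem:prune}(a,b), since $(1+3\epsilon)^{2\ell+1}\le2$.

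By Lemma~\ref{lem:levels}(c), the end of a walk has enough exit edges with probability at least $0.4$. An exit has at most $2d$ neighbors. Each of them is the end of $O(W/N)$ walks, and continues along a given edge with probability at most $4K^2/d$.
\end{proof}

\begin{lemma}\label{lem:routes}
We can choose $\omega,\omega'$ of the form $p/r$ so that $C_j(x)\le\nu_j\Delta_j$ and $C'_j(x)\le\nu'_j\Delta_j$ for all $x$ whenever Rule 6 does not apply. At all times these bounds hold up to a factor $4$, every edge of $G$ lies on at most $K^7$ live $j$-routes, and virtual cores satisfy~\eqref{eq:thin}.
\end{lemma}

\begin{proof}
Note that $\nu_j\le2L\omega$ and $\nu'_j\le2L\omega'$. Call an occurrence of $x$ on a $j$-route \emph{new} if it is not counted by the corresponding counter $I_j$ or $I'_j$. We bound the expected number of new occurrences in one batch, divided by $\Delta_j$.

\emph{Parents taken from lists.} These contribute at most $p/r$, by Lemma~\ref{lem:levels}(b).

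\emph{Extensions through real cores.} The start measure is at most $2\nu_{j+1}$, so each member gets at most $p_0\nu_{j+1}$. By Rule 5, a side of size $N$ contains the targets of $O(\log^2n)\,N\Delta_{j+1}/K^3$ retained routes. So, by Lemma~\ref{lem:walk}, each exit gets $O(\log^2n/K)\le1/r$.

\emph{Extensions through virtual cores.} By the above, the start measure is at most $w=2\nu_{j+1}+p/r$. A slot $y$ of a drawn edge gets $O(w)$. Each core edge is drawn with weight at most $pw/\Delta_j$, and a resource lies on at most $\nu'_j\Delta_j$ live $j$-routes. So the resources on the appended paths get at most $pw\nu'_j\le p/r^2\le1/r$. By Lemma~\ref{lem:prune}(b), the new targets get $O(pw\nu'_j)\le 1/r$ as well.

In total, a new target gets at most $p/r$, where this $p$ does not depend on $\omega$ or $\omega'$. A new resource gets at most $p/r+p_0\nu_{j+1}$. The routes of a batch are independent and $\Delta_j\ge K^{20}$, so the actual numbers are whp at most twice these bounds. Multiply by the number of batches. We choose $\omega$ to exceed the first result, and then $\omega'$ to exceed the second. Since $\nu_j\ge(1+5\epsilon)\nu_{j+1}+\omega$, and likewise for $\nu'_j$, Rule 6 gives the bounds on $C_j$ and $C'_j$.

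One batch raises $I_j$ by at most $2\nu_{j+1}\Delta_j$ whp, and similarly for $I'_j$. This gives the factor $4$. Together with the bound on multiplicities in Rule 5, it gives~\eqref{eq:thin}.

Finally fix an edge of $G$, and count its expected occurrences in one batch. Parent routes contribute at most $2K^7/K$. Lists contribute $O(r)$. Steps in real cores contribute at most $pK^5$, because real cores of level $k$ have degree at least $\Delta_k/K^3$. Appended routes contribute at most $K^7p/r$. Chernoff's bound and a sum over the batches give at most $K^7$.
\end{proof}

Batches alone would lose a factor $\log n$ in $I_j$ at each stage. Flushes prevent this, and the next lemma shows that they are rare.

\begin{lemma}\label{lem:flush}
The number of flushes at level $j$ is at most $\frac1K\sum_{i\ge j}E_i$.
\end{lemma}

\begin{proof}
We count the flushes caused by $I'_j$; the argument for $I_j$ is the same. Let $F$ be their number so far, and put $\mu=(1+3\epsilon)\nu'_{j+1}\Delta_j$. We may assume $j<L-1$, so that $\mu\ge K^{19}$.

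A \emph{record} specifies the time at which each $j$-list, taken in order of creation, was destroyed. It also specifies the resource, time and cause of every flush at a level $\ge j$. The true record has $O(\log n)\cdot(1+\sum_{i\ge j}E_i)$ bits.

Fix any record. When a $j$-route is drawn, let $y$ be the number of flushes in the record, of the kind we are counting, whose counter includes this route. Given the record, $y$ is determined by the past and the choice of the parent. Also $0\le y\le\ell^*$, since a route is counted by at most one flush for each resource of its parent. Therefore
\[\exp\Big(\frac1{\ell^*}\sum\big(\epsilon y-(e^{\epsilon}-1)\,\mathbb E[y\mid\text{past}]\big)\Big)\]
is a supermartingale. By Ville's inequality and a union bound, whp its exponent never exceeds $O(\log n)$ plus twice the length of the record, for all records simultaneously.

Now take the true record, and one of its $F$ flushes, at a resource $x$. Its counter exceeds $(1+\epsilon)\mu$. Consider the lists that contribute to this counter. When such a list was drawn, its owner had at least $(1-2\epsilon)\Delta_{j+1}$ possible parents. Those containing $x$ are still counted by $C'_{j+1}(x)$ at the time of the flush: their list still exists, and $x$ has not been flushed since. So the conditional expectations for this flush sum to at most $\nu'_{j+1}\Delta_j/(1-2\epsilon)\le\mu$.

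The exponent is thus at least $F\mu\epsilon^2/(4\ell^*)$. Comparing with the length of the record proves the lemma.
\end{proof}

\subsection{Bounding the update time}

\begin{theorem}\label{thm:events}
We have $\sum_kE_k\Delta_k=\tO(T)$. The total time outside {\sc Repair} is $\tO(T)$.
\end{theorem}

\begin{proof}
Write $E_k=R_k+S_k$, for the real events and the stage events. Each inequality below charges effects to earlier causes. So it holds for every prefix of the execution, and in particular the rules terminate.

\head{Real events.}
Let $Y=E_{k+1}+K^3T/\Delta_k$. This bounds the changes to $V_k$, and also $T/\theta$ and $T/d$.

Consider the potential $\sum_w\ln(\max(\theta,|U(w)|)/\theta)$. A vertex entering $V_k$ raises it by $O(\log n)$, and an edge insertion by $O(1/\theta)$. Nothing else raises it. Between its reviews, a guard has $\theta<|U(w)|\le1.5|\mathrm{list}|$. So each lost entry of a guard lowers the potential by at least $1/(1.5|\mathrm{list}|)$. Losing half of a list lowers it by $1/3$, and a withdrawal under Rule 3 lowers it by $1/(2r)$. Hence Rule 3 causes at most $prY$ reviews and withdrawals.

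Let $F$ count the freed members, and let $X$ count the changes to exits. Let $\sigma$ count the insertions under Rule 1 of vertices that were not already heavy. Every vertex that becomes plain ends a period that began with such an insertion. So does every vertex of a batch that joins a core, and the plain vertices that join cores are equally many.

The number of edges between plain vertices grows by at most $\delta$ when a vertex becomes plain, and falls by more than $4\delta$ when one rises. So there are at most $\sigma/4+Y$ rises, and
\[\sigma=O(prY+F).\]
The set of plain vertices changes $O(\sigma+prY)$ times. By Lemma~\ref{lem:levels}(b), the number of insertions of heavy vertices that lost half of their lists is within the same bound.

A new plain vertex has at most $4\theta$ exit neighbors, and a plain vertex is on the lists of at most $\theta$ upper exits. So the withdrawal conditions of Rule 2 apply $O(\sigma/r+prY)$ times. At most $prY$ exits are pruned, because pruning is caused only by deleted edges and by members that leave $V_k$ or become guards.

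An insertion of a core causes $O(N\log n/K^2)$ changes to exits. It is paid for either by the $N$ members that joined at its birth, or by $\Omega(N/K^2)$ lost exits, where $d$ edge deletions count as one. Thus
\[X\le prY+(p/r)\,\sigma .\]
Changes to slots are stage events, so~\eqref{eq:freed} gives $F\le p\,(prY+S_k+X)$. As $p/r$ is small, the three inequalities give $\sigma,F,X\le prY+pS_k$. Each insertion causes $O(\log n)$ new lists. Therefore
\begin{equation}\label{eq:real}
R_k\le prY+pS_k .
\end{equation}

\head{Stage events.}
By Lemma~\ref{lem:routes}, the number of $k$-routes that die is at most
\[D=(p/r)\,\Delta_k\sum_{i\ge k}E_i+K^7T .\]
At most $\sum_{i>k}E_i$ thieves enter or leave stage $k$ because of higher levels. So the total wear of the virtual cores of level $k$ is $O(pD/\Delta_k+\sum_{i>k}E_i)$, and~\eqref{eq:freed} bounds the thieves and slots that they free. At most $D/(\epsilon\Delta_k)$ further thieves are inserted because of dead routes.

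Each insertion causes $O(\log n)$ processings of that thief, and a processing accounts for $O(1)$ events. Adding the flushes of Lemma~\ref{lem:flush},
\begin{equation}\label{eq:stage}
S_k\le p\sum_{i>k}E_i+(p/r)\,E_k+pK^7T/\Delta_k .
\end{equation}

\head{Summing up.}
Substitute~\eqref{eq:stage} into~\eqref{eq:real}, and absorb the term $(p/r)E_k$ into the left side. This gives
\[E_k\le pr\sum_{i>k}E_i+K^8T/\Delta_k .\]
Multiply by $\Delta_k$ and sum over $k$. The first term contributes at most $(2pr/K)\sum_iE_i\Delta_i$. Hence $\sum_kE_k\Delta_k\le2(L+1)K^8T$.

An event of level $k$ pays for scanning $\Delta_k$ neighbors, for drawing a list, for the routes it kills, and for its share of the processing of a batch. The whole life of a core costs $\tO(Nd)$, which is paid for by the $2N$ events at its birth. So each event of level $k$ costs $\tO(\Delta_k)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

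An edge with both endpoints unmatched would lie in $G_0$ and avoid $M'$, and the last step of the algorithm excludes this. So $M$ is maximal. By Property~\ref{prop:repair} and Theorem~\ref{thm:events}, whp every prefix of $T\le2n^3$ updates takes time $\tO(T)$.

We restart after every $n^3$ updates by inserting the current edges into a fresh copy of the data structure. With counters we check, after each update, that $M'$ is a matching of $G$ that covers $V\setminus V_0$. If this check fails, or a rule cannot be executed, or the time bound is exceeded, then we recompute a greedy matching after every update until the next restart. This happens with probability at most $n^{-10}$, so it adds nothing significant to the expected time. \qed

\section{Describing the {\sc Repair} subroutine}\label{sec:repair}

{\sc Repair} first maintains layers and links in every core. It then reserves a small number of random paths, called samples. Only in the last step does it look at the matching, in order to decide which samples are on.

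\subsection{Layers and links}

Fix a core, real or virtual, of level $j$, size $N$ and degree $d$. Put $N_0=N$, and $N_i=2^{-i-1}\gamma N$ for $i\ge1$. Let $m$ be the first $i\ge1$ with $N_i\le2\sqrt r$ or $N_i\le N/K^{3j+3}$. The core is \emph{closed} if $N_m\le2\sqrt r$, and \emph{open} otherwise. In both cases $N_m\ge\sqrt r$.

To build layer $i\in\{1,\dots,m\}$, choose a set $Z_i$ of $N_i$ present reserve vertices on each side, disjoint from the earlier layers. Choose $\epsilon N_i$ of them on each side uniformly at random. These are the \emph{ports} $Z_i^*$. \emph{Layer} $i$ consists of the vertices of $Z_i$ that have been present ever since. \emph{Layer} $0$ consists of all other present vertices. For these sets, $|Y|$ denotes the original number of vertices on one side.

A \emph{link} is a path in the core, of odd length, that repeats no resource. We define random links $\Link(u,Y)$ from a present vertex $u$ to $Y\in\{Z_i,Z_i^*\}$. Let $h=\lceil\frac12\log_2d\rceil$. The \emph{base} $Y'$ of $Y$ is $Z_{i-h}$ if $i>h$, and the whole core otherwise. A link to the whole core is a walk. As $d\ge K^{j+17}$, we have $m\le6h$, so the following recursion has constant depth.

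When layer $i$ is built, each $z\in Y$ \emph{stores} $d$ independent outputs of $\Link(z,Y')$. Let $s$ be the largest number of stored links that end at one vertex of $Y'$. A stored link dies when one of its edges is deleted or one of its core vertices stops being present. We compute $\Link(u,Y)$ as follows.
\begin{enumerate}
\item Compute $\Link(u,Y')$, which ends at some $y$. Append $\Link(y,Y')$, which ends at some $y'$.
\item Choose a random number in $\{1,\dots,s\}$. Append, in reverse, the stored link with this number among those that end at $y'$.
\item Retry if there is no such link, if it is dead, or if a resource is repeated.
\end{enumerate}
When an $\eta$ fraction of the links stored by $Z_i$, or by $Z_i^*$, is dead, we rebuild layer $i$ and all deeper layers. In particular, at most $2\eta N_i$ vertices of $Z_i$ are missing from layer $i$.

\begin{lemma}\label{lem:link}
An attempt at $\Link(u,Y)$ succeeds with probability at least $1/2$. Moreover:
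\begin{enumerate}
\item[(a)] It ends at any given vertex with probability at most $1.1/|Y|$.
\item[(b)] For any $z$ and any resource $x\notin\{u,z\}$, it ends at $z$ and contains $x$ with probability at most $p/(\sqrt r\,|Y|)$. A resource other than $y'$ is contained in at most $ps/\sqrt r$ of the stored links that end at $y'$.
\item[(c)] Suppose that the start measure is supported on $Z$, is at most $w$ everywhere, and has total $O(w|Y|)$. Then in expectation each core edge is used at most $p_0w/d$ times, and each core vertex is interior at most $p_0w\gamma$ times.
\end{enumerate}
Maintaining the layers takes time $\tO(Nd)$ over the life of the core.
\end{lemma}

\begin{proof}
We use induction on the depth of the recursion, proving (a) in the form $(1+O(\xi))/|Y|$. The constants grow with the depth, which is bounded.

\emph{Walks.} Lemma~\ref{lem:walk} gives (a). For (b), the first $\ell+1$ edges contain $x$ with probability at most $p/r$, by~\eqref{eq:thin}. The remaining $\ell$ steps then end at $z$ with probability at most $2/N$. If instead $x$ is in one of the last $\ell$ edges, we sum backwards from $z$. Each backward step has total weight at most $1+3\epsilon$, and its edges that contain $x$ have weight at most $p/r$. The vertex reached after $\ell+1$ steps has probability at most $2/N$. For (c), every vertex has at most $1.1\gamma d$ edges into $Z$. So the measure after the first step is at most $p_0w\gamma$, and Lemma~\ref{lem:prune}(a,b) applies.

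\emph{Stored links.} We have $d|Y|/|Y'|\ge K^7$ and $|Y|/|Y'|\le\gamma$. The stored links are independent, so Chernoff's bound and the claims for $Y'$ give the following, whp.
\begin{itemize}
\item $d|Y|/|Y'|\le s\le(1+O(\xi))\,d|Y|/|Y'|$.
\item Any resource other than $z$ lies in at most $pd/\sqrt r$ of the links stored by $z$.
\item The second sentence of (b) holds. Here we also use $|Y|\ge\epsilon\sqrt r$, for the case that the resource is the vertex storing the link.
\item Each core edge lies in at most $p_0$ stored links. Each core vertex lies in at most $p_0\gamma d$ stored links other than its own.
\end{itemize}

\emph{The inductive step.} Each pair consisting of $y'$ and a number is chosen with probability at most $(1+O(\xi))/(s|Y'|)$. Only an $O(\xi)$ fraction of these pairs is empty or dead. By (b) for $Y'$ and the second sentence of (b), a repetition has probability at most $p/\sqrt r$. So an attempt fails with probability $O(\xi)$. A vertex $z$ stores $d$ links, which gives (a).

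For (b), suppose first that $x$ lies in the first part. This has probability at most $p/\sqrt r$, and given the first part we end at $z$ with probability $O(1/|Y|)$. If $x$ is inside the second part, then sum (b) for $Y'$ over the $d$ links stored by $z$. If $x$ lies in the stored link, then use the second item above.

For (c), the first part is covered by induction. The measures of $y$ and $y'$ are $O(w|Y|/|Y'|)=O(w\gamma)$. So the second part is covered by induction if $Y'\subseteq Z$, and by Lemma~\ref{lem:walk} otherwise. Each stored link is used $O(w/d)$ times, and the last item above applies.

Finally, a rebuild from layer $i$ costs $\tO(N_id)$ and follows $\Omega(\eta\epsilon N_id)$ deaths of stored links. During the life of the core there are $O(Nd)$ edge deletions and $O(N)$ changes of presence. By the last item above, they cause $\tO(Nd)$ deaths.
\end{proof}

A link is \emph{on} if its odd-numbered edges are on and its even-numbered edges are off, and it is \emph{off} in the opposite case. An edge of a real core is on if it is in the matching. An edge of a virtual core is on or off when its path is.

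An \emph{escape} from a present vertex starts with a walk and ends at a vertex with $\lambda=0$.
\begin{itemize}
\item In a real core the walk is a path. We extend it repeatedly until its target has $\lambda=0$.
\item In a virtual core, a walk from a slot ends at a thief $v$. A walk from a thief ends with an edge whose path has some target $v$, and in this case we drop the final slot. In both cases we continue from $v$ by repeated extensions, as if $v$ were the target of a path.
\end{itemize}
An escape is on when its walk is on and the even-numbered edges of its continuation are in the matching. It is off when its walk is off and the odd-numbered edges of its continuation are in the matching. So turning it on covers exactly two more ends, its start and its final target.

\subsection{Samples}

The following \emph{sources} draw independent \emph{samples}.
\begin{itemize}
\item A vertex $u$ of layer $0$ draws $q$ \emph{side samples} from $P_u$, conditioned on the other endpoint being present. Put $s_0=|Z_1^*|d/N$. If $u$ has at least $0.4s_0$ undeleted edges to ports in layer $1$, then it also draws $q$ of these uniformly, as \emph{down samples}.
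\item A vertex $u$ of layer $i\ge1$ draws $q$ side samples $\Link(u,Z_i)$. If $i<m$, it also draws $q$ down samples $\Link(u,Z_{i+1}^*)$. In an open core, the vertices of layer $m$ draw $q$ escapes instead.
\item A sparse thief draws $q$ live routes uniformly from its $0$-list.
\end{itemize}

A side or down sample has a \emph{far end} in its core. The \emph{footprint} of a sample is the set of resources it contains, other than its source and its far end. A resource is \emph{claimed} if it is in the footprint of a current sample. A sample is \emph{clean} if its footprint meets no other footprint.

Every random choice made in drawing a sample is a choice from one of the following \emph{menus}. We give the nominal size of each.
\begin{itemize}
\item The edges at a core vertex ($d$).
\item Its edges to exits ($d/K^2$), and its edges to $Z_1^*$ ($s_0$).
\item The stored links that end at a vertex ($s$).
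\item A $0$-list ($\Delta_0$).
\end{itemize}
We also regard each set $Z_i$ as a menu, of nominal size $N_i$. A menu of nominal size $t$ has $O(t)$ options, and each is chosen with probability $O(1/(\eta t))$. Any resource other than the vertex that owns the menu lies in at most $pt/\sqrt r$ options.

All sources of all cores and all sparse thieves are kept in one system of batches. Processing a batch redraws all its samples. After the layers have been updated, we insert a source in each of the following cases.
\begin{enumerate}
\item It is new, or its own layer or the next one was rebuilt.
\item It is in layer $0$ or is a sparse thief, and a distribution that it samples from has changed.
\item An edge of one of its samples was deleted, or a resource of one of them underwent an event.
\item A new menu was created, and one of its footprints contains a resource of that menu.
\end{enumerate}
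The old samples of all these sources are discarded before any new sample is drawn.

\begin{lemma}\label{lem:clean}
The following hold whenever {\sc Repair} has finished drawing samples.
\begin{enumerate}
\item[(a)] Each resource is contained in $\tO(1)$ samples.
\item[(b)] In a menu of nominal size $t$, at most $\eta^2t$ options contain a claimed resource other than the owner of the menu.
\item[(c)] Among the $q$ samples of one kind of any source, all but $\epsilon q$ are clean and have no claimed far end.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that, in one batch, the expected number of footprints containing a given resource is at most $\kappa=p_0\gamma+p/r$.

Sparse thieves contribute at most $2q\nu'_0$. The samples of layer $0$, the links, and the initial walks of escapes use each core edge at most $p/d$ times in expectation. They make each core vertex interior at most $p_0\gamma$ times. For links and walks this is Lemma~\ref{lem:link}(c). A resource lies on at most $\nu'_j\Delta_j$ edges of virtual cores of level $j$. So the paths of virtual edges contribute at most $p/r$.

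It remains to treat the continuations of escapes. Let $a_j$ be the largest expected number of escapes that reach a given vertex with $\lambda=j$ at the end of their walk or of an extension. The last layer of an open core of level $j$ has density at most $K^{-3j-3}$. So the ends of the walks contribute at most $2qK^{-3j-3}$, by Lemma~\ref{lem:walk}.

A step from a thief along a virtual edge multiplies this measure by at most $p/r$, as in Lemma~\ref{lem:routes}. An extension through a real core of level $i$ gives each exit $O(K^2a_i)$. A vertex is an exit of at most one core per level. Hence
\[a_j\le3qK^{-3j-3}+O(K^2)\sum_{i>j}a_i ,\]
and so $a_j\le4qK^{-3j-3}$. The other resources of the extensions get at most $p\sum_ja_j\le1/r$. This proves the bound $\kappa$.

Part (a) follows by Chernoff's bound and a sum over the batches, since the expected number of samples with a given far end is also $\tO(1)$.

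For (b), case 4 above ensures that every claim on a resource of a menu was drawn after the menu was created. One batch hits $O(\kappa\ell^*t)$ options in expectation, and one sample hits at most $\ell^*pt/\sqrt r$. Chernoff's bound and a sum over the batches give at most $\eta^2t$.

For (c), fix a source $u$, and reveal its samples after all the others in its batch. By (b), each choice from a menu meets a resource claimed by another source with probability $O(\eta)$. A sample makes $O(\ell^*)$ choices in expectation, including retries. So it meets such a resource with probability at most $\epsilon/10$, and whp at most $\epsilon q/4$ samples do.

In the same way, a sample contains any fixed resource other than $u$ with probability at most $p/\sqrt r$. So whp each such resource is in $O(\log n)$ samples of $u$. Also only $O(\log n)$ samples of $u$ meet an earlier sample of $u$, and by reversing the order, only $O(\log n)$ meet a later one.

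Finally, each batch that is drawn later spoils $O(\ell^*(\kappa q+\log^2n))$ samples of $u$, by the argument for (b). Over the $O(\log n)$ current batches this is less than $\epsilon q/4$.
\end{proof}

By (a), each event or edge deletion causes $\tO(1)$ insertions, and a new menu causes $\tO(1)$ insertions per option. The changes to the distributions of layer $0$ and to the layers number $\tO(Nd)$ per core. Drawing samples creates no menu. So sources are inserted $\tO(T+\sum_kE_k\Delta_k)$ times in all. Each redraw takes time $\tO(1)$ and changes the cleanliness of $\tO(1)$ samples.

The adversary can force a source to redraw until it likes the outcome. The next lemma limits what it gains by this. Fix one kind of sample, side or down. Let $H(A,B)$ be the number of current samples from sources in $A$ with far end in $B$, divided by $q$. Let $\bar H(A,B)$ be the sum of the corresponding probabilities at the times when these samples were drawn.

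\begin{lemma}\label{lem:robust}
For all $A$ and $B$, we have $H(A,B)\le\bar H(A,B)+\epsilon(|A|+|B|)$.
\end{lemma}

\begin{proof}
Number all draws by sources in order. Fix $|A|$ of these numbers and a set $B$. By the Azuma--Hoeffding inequality, the bound fails for them with probability at most $\exp(-\Omega(\epsilon^2q(|A|+|B|)))$. There are $n^{O(|A|+|B|)}$ choices.
\end{proof}

\subsection{Choosing which samples are on}

Every clean sample is either on or off, and $M'$ is the union of the resulting edges. The other samples are ignored. A vertex of $G$ is \emph{borrowed} if it is in the footprint of a clean sample and is matched by that sample in its current state. A slot is borrowed if it is in the footprint of a clean sample.

We will arrange that:
\begin{quote}
$(*)$ Every present vertex of a core, and every sparse thief, is an end of exactly one sample that is on if it is not borrowed, and of none if it is borrowed.
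\end{quote}
Here the ends of a sample are its source and its far end, if it has one.

Which vertices of virtual cores are borrowed does not depend on any states. For real cores, it depends only on the states of the samples of virtual cores. So we treat virtual cores first, then real cores, and then sparse thieves.

\begin{lemma}\label{lem:balance}
A virtual core has equally many unborrowed present vertices on its two sides. The same holds for a real core, once $(*)$ holds in all virtual cores.
\end{lemma}

\begin{proof}
In a virtual core, links and escapes borrow equally many thieves and slots. An extension through it borrows one of each. So the claim follows from Rule 4.

In a real core, the interior of a link is balanced between the two sides. So is the part of an escape inside the core where it starts, and so is an extension through the core, counted together with the member at which it begins.

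Any other borrowed member is the target of a virtual edge $(a,y)$, and lies on the side to which $y$ belongs. Either this edge is on, or it was drawn by an extension that uses $y$. Each present slot accounts for exactly one such member. Indeed, it is used by one extension, or it is interior to one link or walk, where exactly one of its two edges is on, or it is an end of exactly one sample that is on. Rule 4 now gives the claim.
\end{proof}

Fix a core. A port is \emph{taken} if it is the far end of a down sample that is on. Let $D_i$ be the set of vertices of layer $i$ that are neither borrowed nor taken. Each vertex of $D_i$ is to be served in one of three ways:
\begin{itemize}
\item by a side sample that joins it to another vertex of $D_i$;
\item by one of its own down samples, ending at an unborrowed port that nobody else takes;
\item by one of its own escapes.
\end{itemize}
A vertex of $D_i$ that is not yet served is a \emph{hole}. We keep the invariant that at most $\xi|Z_{i+1}^*|$ ports of layer $i+1$ are taken.

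Call a side sample \emph{usable} if it is clean and its far end is in $D_i$. Each source has at most $4\epsilon q$ unusable side samples. This follows from Lemma~\ref{lem:clean}(c), because whp at most $2\epsilon q$ of its side samples end in $Z$ (for $i=0$) or at ports (for $i\ge1$). By Lemmas~\ref{lem:prune} and~\ref{lem:link}, side samples satisfy
\begin{equation}\label{eq:Hbar}
\bar H(A,B)\le(1+\epsilon)P(A,B)\ \text{ for } i=0,\qquad\quad \bar H(A,B)\le1.1|A||B|/N_i\ \text{ for } i\ge1 .
\end{equation}

\begin{lemma}\label{lem:hall}
In a layer with side samples, we can find in time $\tO(N_i)$ a matching of usable side samples that covers the smaller side of $D_i$.
\end{lemma}

\begin{proof}
Let $A$ be a subset of one side of $D_i$ with $|A|\le0.6N_i$. Let $B$ be the set of far ends of its usable samples, so that $H(A,B)\ge(1-4\epsilon)|A|$. If $|B|\le(1+\psi)|A|$, then Lemma~\ref{lem:robust}, \eqref{eq:Hbar} and Lemma~\ref{lem:prune}(c) give $H(A,B)\le(1-\psi/2)|A|$. This is a contradiction, so $|B|>(1+\psi)|A|$.

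Suppose that a matching leaves a vertex uncovered on each side. Grow alternating search trees from both. Within $O(\log n/\psi)$ steps, either one of them finds an augmenting path, or each reaches more than $0.6N_i$ vertices of the same side, and they meet. So the algorithm of Hopcroft and Karp~\cite{HK} finishes in $O(\log n/\psi)$ phases.
\end{proof}

\begin{lemma}\label{lem:dump}
A hole in layer $i<m$ can be served in time $\tO(1)$ whp, keeping all served vertices served. This changes the set of taken ports by at most one.
\end{lemma}

\begin{proof}
Let $W$ be the set of vertices of $D_i$, on the side of the hole, that have no clean down sample to an unborrowed, untaken port. Let $Y$ be the set of taken ports. If a vertex of $W$ has down samples, then at least $(1-\epsilon)q$ of them end in $Y$.

For $i\ge1$, Lemmas~\ref{lem:link}(a) and~\ref{lem:robust} give $(1-\epsilon)|W|\le1.1\xi|W|+\epsilon(|W|+|Y|)$. Hence $|W|\le N_i/10$.

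Now let $i=0$. At least $0.9s_0N$ undeleted edges join this side of layer $0$ to ports in layer $1$. The ports are a random $\epsilon$ fraction of $Z_1\subseteq Z$, and $s_0=\epsilon\gamma d/4$, so whp each vertex has at most $5s_0$ such edges. Hence at least $N/10$ vertices have down samples. A port receives total probability at most $2d/(0.4s_0)$ from them. By Lemma~\ref{lem:robust}, at most $6\xi N$ of these vertices lie in $W$. Thus $|W|\le0.92N$.

Start at the hole, and repeat the following for at most $\ell$ steps.
\begin{enumerate}
\item If the current vertex is not in $W$, then let it take a port, and stop.
\item Otherwise follow one of its side samples at random, to a vertex $v$. Abort if the sample is not usable.
\item If $v$ is a hole, or is served by a down sample, then stop. Otherwise move to the partner of $v$.
\end{enumerate}
On stopping, erase the cycles of this alternating walk and switch the samples along it. If $v$ was served by a down sample, then turn that sample off.

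To bound the failure probability, view $H$ as a matrix with rows $W$. By Lemma~\ref{lem:robust} and~\eqref{eq:Hbar}, we have $H(A,B)\le(1+6\epsilon)|B|+\epsilon|A|$ for all $A\subseteq W$ and all $B$. By the max-flow min-cut theorem, there is a matrix $H'\le H$ with row sums at least $1-\epsilon$ and column sums at most $1+6\epsilon$. The same two facts show that $H'$ satisfies the last hypothesis of Lemma~\ref{lem:mix} with $s=(1-\xi)N_i$.

The map from $v$ to its partner is injective, so composing $H'$ with it preserves these hypotheses. Hence the walk follows $H'$ and stays in $W$ for $\ell$ steps with probability at most $|W|(1+\xi)/s\le0.93$. It leaves $H'$ or aborts with probability at most $5\epsilon\ell\le\xi$. So $O(\log n)$ attempts suffice.
\end{proof}

We treat the layers in increasing order. A \emph{change} to layer $i$ is a vertex entering or leaving $D_i$, or one of its samples that was on becoming unavailable.

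Usually we turn off the affected samples and serve each hole by Lemma~\ref{lem:dump}. Instead, we \emph{recompute} layer $i$ and all deeper layers if layer $i$ or $i+1$ has been rebuilt, or if layer $i$ has had $\xi|Z_{i+1}^*|/4$ changes since it was last recomputed. To recompute a layer, we turn off all its samples, apply Lemma~\ref{lem:hall}, and serve the remaining holes by Lemma~\ref{lem:dump}.

All earlier layers are fully served at that moment. So, by Lemma~\ref{lem:balance}, the two sides of $D_i$ differ in size by at most the number of missing or borrowed vertices in the deeper layers. By Lemma~\ref{lem:clean}(b) and the rule for rebuilding, this is $O(\eta N_{i+1})\le\xi|Z_{i+1}^*|/2$. Each later change creates at most two holes, so the invariant on taken ports is kept.

The last layer of a closed core has $\tO(1)$ vertices, and we recompute it after every change. Its two sides are equal, so Lemma~\ref{lem:hall} serves all of it. In the last layer of an open core, each vertex of $D_m$ turns on one clean escape. This establishes $(*)$ in the core.

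\subsection{Justifying Property~\ref{prop:repair}}

After the cores, we treat the sparse thieves in order of decreasing rank. A sparse thief that is not borrowed turns on one clean sample, which exists by Lemma~\ref{lem:clean}(c). Its target has lower rank. So $(*)$ holds everywhere.

\head{Correctness.}
The footprints of clean samples are disjoint. A vertex is matched either because it is borrowed or because it is an end of a sample that is on. By $(*)$, no vertex is matched twice, so $M'$ is a matching. Every vertex outside $V_0$ is present in a real core, or is a thief present in a virtual core, or is a sparse thief. By $(*)$ it is covered.

\head{Running time.}
We have already bounded the time for layers and samples. Each change in the set of clean samples, and each event, causes $\tO(1)$ changes to layers directly.

A vertex that enters or leaves $D_i$ creates one hole or releases one port, but not both. By Lemma~\ref{lem:dump}, it causes at most one change to $D_{i+1}$. A sample that becomes unavailable causes at most two. So changes do not multiply as they move through the $O(\log n)$ layers.

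A recomputation from layer $i$ costs $\tO(N_i)$, as the layers shrink geometrically. It is paid for by the changes that triggered it, or by a rebuild. Thus a core spends $\tO(1)$ amortized time per direct change.

Switching a sample of a virtual core causes $\tO(1)$ changes to real cores. Switching a sample of a real core changes no other core. Switching an escape, or a sample of a sparse thief, affects one vertex with $\lambda=0$. This starts one chain of sparse thieves of decreasing rank, which has length $O(\log n)$. The total time is therefore $\tO(T+\sum_kE_k\Delta_k)$. \qed

\appendix

\section{Finding and Pruning Cores}\label{app}

\subsection{Proof of Lemma~\ref{lem:extract}}

We use two published results.

The first is the expander decomposition of Saranurak and Wang~\cite[Theorem 1.2 and its weighted version]{SW}. Given a multigraph with $e$ edges and $\phi_0\in(0,1)$, it finds with high probability, in time $\tO(e/\phi_0)$, a partition of the vertices that cuts $\tO(\phi_0e)$ edges. Every part has conductance at least $\phi_0$, even when volumes are measured by the original degrees.

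The second is the matrix Bernstein inequality~\cite{Tr}. Let $X_i$ be independent mean-zero matrices of dimension $n^{O(1)}$ and norm at most $R$. Suppose that $\sum_i\mathbb E X_iX_i^{\top}$ and $\sum_i\mathbb E X_i^{\top}X_i$ have norm at most $v$. Then whp $\|\sum_iX_i\|=O(\sqrt{v\log n}+R\log n)$.

Repeatedly remove vertices of degree less than $\Delta/(2\Lambda)$. This keeps at least half of the edges. Decompose with $\phi_0=4\sqrt\phi$, which keeps at least half of the rest. In a nontrivial part, every degree is at least $\delta_0=\phi_0\Delta/(2\Lambda)$. By Cheeger's inequality, its normalized biadjacency matrix has second singular value at most $1-8\phi$. We check the degrees and the cut edges directly, and the singular value up to an error $\phi$ by power iteration, and repeat if necessary. This makes the failure probability $n^{-c}$ even when $H$ is small.

Fix a part. Let $A$ be its biadjacency matrix, let $\deg$ denote degrees inside it, and let $B_{uv}=A_{uv}/\sqrt{\deg u\deg v}$. Then $\|B\|=1$ and $\sigma_2(B)\le1-6\phi$. Keep each vertex $v$ independently with probability $\pi_v=\deg v/\Delta$. For kept $u,v$ put
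\[X_{uv}=\frac{B_{uv}}{\sqrt{\pi_u\pi_v}}=\frac{A_{uv}\Delta}{\deg u\deg v}\ \le\ \frac{\epsilon^6d\,\Delta}{\delta_0^2}\ \le\ \epsilon^6 .\]
Each row and column sum of $X$ has expectation $1$. So whp all of them are $1\pm\zeta$, where $\zeta=O(\epsilon^3\sqrt{\log n})\ll\eta$.

Let $Y$ consist of the kept columns $B_v/\sqrt{\pi_v}$. Then $YY^{\top}$ is a sum of independent rank-one matrices of norm at most $\epsilon^6$, with mean $BB^{\top}$. So whp $\|YY^{\top}-BB^{\top}\|\le\zeta$. Next, $X^{\top}X$ is a sum over the kept rows of independent rank-one matrices of norm at most $2\epsilon^6$, with mean $Y^{\top}Y$. So whp $\|X^{\top}X-Y^{\top}Y\|\le\zeta$. By Weyl's inequality, $\sigma_2(X)\le1-5\phi$.

Now keep each edge between kept vertices $u,v$ independently with probability $d\Delta/(\deg u\deg v)\le1$. The resulting matrix has mean $dX$, and whp it is within $\zeta d$ of its mean in norm. Its degrees are $(1\pm O(\zeta))d$. So the sizes of its two sides differ by a factor $1\pm O(\zeta)$.

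Discard random vertices from the larger side until the sides are equal. Whp this changes each degree by $O(\zeta d)$, and it does not increase $\sigma_2$. The result is a core. A part with $e'$ edges yields a core of size $(1-o(1))e'/\Delta$, and the parts have at least $h\Delta/(4\Lambda)$ edges in all. \qed

\subsection{Proof of Lemma~\ref{lem:prune}}

The second eigenvalue of the Laplacian of the original core is at least $(\phi-\eta)d$. So every vertex set $W$ satisfies
\begin{equation}\label{eq:exp}
e(W,\overline W)\ge(\phi-\eta)\,d\,|W||\overline W|/(2N).
\end{equation}
Call an edge \emph{live} if it is undeleted and has no pruned endpoint. For an unpruned $u$, let $x_ud$ be the number of its live edges, and let $g_ud$ be the number of its other edges. Put $\vartheta=\phi/24$ and $b=\eta d$.

\head{Balancing.}
Each unpruned $u$ \emph{selects} $b_u=\lceil b(1-\vartheta x_u)\rceil$ of its live edges. If it has too few, then it is pruned. The \emph{load} of $v$ is the number of edges at $v$ that are selected by their other endpoint. We balance the loads by local search with lazy notifications, as in~\cite{SaW}.

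Let $\tau_0=c_0\epsilon^2b/\log n$ for a small constant $c_0$. Each vertex posts its load to its neighbors whenever the load has moved by $\tau_0$. If the posted load at a selected edge of $u$ exceeds that at an unselected live edge of $u$ by more than $3\tau_0$, then $u$ swaps the two edges.

A swap lowers the sum of the squared loads by at least $\tau_0$. This sum is initially $O(Nd^2)$, and each of the $O(Nd)$ other changes raises it by $O(d)$. So the total time is $\tO(Nd)$. When no swap applies, the corresponding true loads differ by at most $5\tau_0$.

\head{Pruning.}
Suppose that some $v$ has load more than $(1-\vartheta+2\epsilon)b$. Let $B_0=\{v\}$. Let $A_t$ be the set of vertices that select an edge into $B_t$. Let $B_{t+1}$ consist of $B_t$ and the endpoints of the unselected live edges of $A_t$. Stop at the first $t$ with $|B_{t+1}|\le(1+\epsilon/4)|B_t|$, and prune $A=A_t$ and $B=B_{t+1}$. The search is paid for by the edges of the pruned vertices.

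We have $t=O(\log n/\epsilon)$, so all loads in $B_t$ are at least $(1-\vartheta+\epsilon)b$. Also $b_u/b\le1-\vartheta+\vartheta g_u+2\eta$. Write $g(A)=\sum_{u\in A}g_u$. Counting the selected edges into $B_t$ gives
\begin{equation}\label{eq:crown1}
|B|\le(1-\epsilon/2)|A|+2\vartheta g(A).
\end{equation}
A vertex of $A$ has at most $2\eta d$ live edges that do not lead into $B$. So the live edges between $A$ and $B$ satisfy
\begin{equation}\label{eq:crown2}
(1-3\eta)|A|-g(A)\ \le\ e(A,B)/d\ \le\ (1+\eta)|B| .
\end{equation}

Let $\Phi$ be the sum of $g_u$ over the unpruned vertices. Pruning $A\cup B$ raises $\Phi$ by at most
\[-g(A)+2\eta|A|+(1+\eta)|B|-e(A,B)/d\ \le\ 3\vartheta g(A)\ \le\ 4\vartheta|A| .\]
Pruning a vertex with too few live edges does not raise $\Phi$. So if $W$ is the pruned set after $\tau d$ deletions, then $\Phi\le2\tau+4\vartheta|W|$.

As long as $|W|\le N$, inequality~\eqref{eq:exp} gives $\Phi\ge\phi|W|/3$. Hence $|W|\le12\tau/\phi$ and $\Phi\le4\tau$. By~\eqref{eq:crown1} and~\eqref{eq:crown2}, the next pruned set has size $O(g(A)/\epsilon)=O(\tau/\epsilon)$. As $\tau\le\beta N$, the condition $|W|\le N$ continues to hold.

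\head{The distributions.}
Give each live edge at $u$ weight $\vartheta/d$, and add $1/b$ if $u$ selects it. The total lies in $[1,1+\eta]$, and $P_u$ is the normalized weight. Part (a) is immediate. Part (b) holds because all loads are at most $(1-\vartheta+2\epsilon)b$.

For (c), enlarge $A$ and $B$ to the same size $k\le(1-\xi)N$. By~\eqref{eq:exp} for $A\cup B$, at most $(1-\xi\phi/2)dk$ original edges join $A$ and $B$. Therefore
\[P(A,B)\le\vartheta(1-\xi\phi/2)k+(1-\vartheta+2\epsilon)k\le(1-2\psi)k . \qed\]

\subsection{Proof of Lemma~\ref{lem:mix}}

We follow Lov\'asz and Simonovits~\cite{LS}. Let $\mu_i$ be a fixed row of $P_1\cdots P_i$, with $\mu_0$ a unit vector. Let $I_i(k)$ be the sum of the $k$ largest entries of $\mu_i$, padded with zeros and interpolated linearly. This function is concave and nondecreasing.

Let $B$ be a set of $k\le s$ columns. Then $\mu_{i+1}(B)=\sum_u\mu_i(u)g_u$, where $g_u=P_{i+1}(u,B)\in[0,1]$. The $g_u$ sum to at most $(1+10\epsilon)k$. Over the $k$ largest entries of $\mu_i$, they sum to at most $(1-\psi)k$. Hence
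\begin{align*}
I_{i+1}(k)&\le I_i((1-\psi)k)+I_i((1+\psi+10\epsilon)k)-I_i(k)\\
&\le(1+10\epsilon)\cdot\tfrac12\big(I_i((1-\psi)k)+I_i((1+\psi)k)\big),
\end{align*}
where the second step uses concavity. By induction,
\[I_i(k)\le(1+10\epsilon)^i\Big(k/s+\sqrt k\,(1-\psi^2/8)^i\Big)\]
for all $k$. This is trivial for $k\ge s$, and it extends to non-integer $k$ because the right side is concave. Take $k=1$ and $i=t$, and use $\psi^{-2}\log n\ll\ell\ll1/\epsilon$. \qed

\end{document}
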